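\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\QQ}{\mathcal{Q}}
\DeclareMathOperator{\diam}{diam}

\title[Abundance of strange non-chaotic attractors]{Abundance of strange non-chaotic attractors in the quasi-periodically forced logistic map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the logistic map with cosine forcing, $(\theta,z)\mapsto(\theta+\omega,\alpha(1+\varepsilon\cos2\pi\theta)z(1-z))$, the standard model in numerical studies of strange non-chaotic attractors (SNAs).

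We prove that, for almost every frequency $\omega$, this map has an SNA for a set of parameters $(\alpha,\varepsilon)$ of positive Lebesgue measure. We also prove that SNAs occur for every Diophantine $\omega$, including the golden mean.

The attractors are created when a period-doubled attracting curve collides with the repelling curve between its two branches, as Heagy and Hammel proposed in 1994. We locate such a collision, and show that the attractor is strange and non-chaotic for many parameters beyond it.
\end{abstract}

\maketitle

\section{Introduction}

In 1984, Grebogi, Ott, Pelikan and Yorke \cite{GOPY} observed that a quasi-periodically forced system can have a geometrically wild attractor without any positive Lyapunov exponent. Such an object is called a \emph{strange non-chaotic attractor} (SNA). It was soon asked whether SNAs are typical, in the sense that they occupy a set of positive measure in parameter space \cite{RBOAG}.

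Much of the numerical work on this question concerns the forced logistic map
\begin{equation}\label{FLM}
\theta_{n+1}=\theta_n+\omega,\qquad z_{n+1}=\alpha(1+\varepsilon\cos2\pi\theta_n)\,z_n(1-z_n)
\end{equation}
and its additively forced version. Heagy and Hammel \cite{HH} proposed that SNAs are born in \eqref{FLM} when a period-doubled curve collides with its unstable parent. The numerical evidence is delicate, because a smooth but very wrinkled curve is easily mistaken for an SNA \cite{JT}.

Most rigorous results concern either pinched systems, in which a fibre is mapped to a point \cite{Keller,AM}, or invertible fibre maps. In the invertible case, parameter sets of positive measure are known \cite{Young,Jager1,Jager2,Raj}. For the logistic family without pinching, Bjerkl\"ov \cite{Bj1} constructed an SNA at a specially tuned parameter, using a forcing with two narrow peaks. Ohlson Timoudas \cite{OT} described how a smooth curve degenerates into that attractor, and his paper is our starting point. Bjerkl\"ov \cite{Bj2} has also treated certain rarely kicked unimodal maps with an attracting 3-cycle.

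In these three papers the forcing is designed to be almost constant outside short intervals. To our knowledge, no SNA has been proved to exist in \eqref{FLM} itself with $|\varepsilon|<1$, for any choice of parameters. We show that SNAs exist there for every Diophantine $\omega$, and that they have positive measure in $(\alpha,\varepsilon)$ for almost every $\omega$.

There are two difficulties. First, a cosine has no narrow peak that could serve as a small parameter. We use the frequency instead. In a window of period $p$ the effective frequency is $p\omega$ mod $1$, which can be made small. The dynamics is then governed by the delay of bifurcations under slow analytic forcing \cite{Neishtadt,Baesens,FS}, and we tune the delay to produce a collision of the kind studied in \cite{Bj1,OT}.

Second, after the collision the attractor crosses the repeller and is folded back onto it again and again. The number of dangerous phases may therefore grow exponentially with time. We exclude frequencies in the tradition of \cite{BC,Young}, but we do not follow the components of the critical set from one scale to the next. We define that set directly by the hyperbolicity of finite orbits, which makes the induction combinatorial.

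\section{Model and results}

Let $\T=\mathbb R/\mathbb Z$, and let $\|\theta\|$ be the distance from $\theta$ to $0$. For a forced map $\Phi(\theta,x)=(\theta+\omega,f_\theta(x))$ we write $\Phi^n(\theta_0,x_0)=(\theta_n,x_n)=(\theta_n,f^n_{\theta_0}(x_0))$. Along an orbit we set
\[
D_{i,j}=\prod_{i\le t<j}f'_{\theta_t}(x_t)\quad(i\le j),\qquad D_{j,i}=1/D_{i,j}.
\]

\begin{dfn}\label{SNA}
Let $\omega$ be irrational. An \emph{SNA of period $p$} is the graph of a bounded measurable function $\psi$, with $f^p_\theta(\psi(\theta))=\psi(\theta+p\omega)$ a.e., such that:
\begin{enumerate}[i)]
\item its Lyapunov exponent $\int\log|(f_\theta^p)'(\psi(\theta))|\,d\theta$ is negative;
\item $|x_{pn}-\psi(\theta_{pn})|\to0$ exponentially fast, for a.e.\ $(\theta_0,x_0)$ in a non-empty open set;
\item every function that equals $\psi$ a.e.\ is discontinuous at a.e.\ point.
\end{enumerate}
\end{dfn}

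A frequency is Diophantine if $\|k\omega\|\ge\kappa k^{-\sigma}$ for some $\kappa>0$, $\sigma\ge1$ and all $k\ge1$.

\begin{mainthm}
Let $U$ be any neighbourhood of $(4,0)$. Let $S_\omega$ be the set of $(\alpha,\varepsilon)\in U$, with $0<\varepsilon<1$ and $\alpha(1+\varepsilon)<4$, for which \eqref{FLM} has an SNA in $\T\times(0,1)$.
\begin{enumerate}[i)]
\item For Lebesgue almost every $\omega$, $S_\omega$ contains a set of positive Lebesgue measure.
\item For every Diophantine $\omega$, $S_\omega$ is non-empty.
\end{enumerate}
\end{mainthm}

These attractors have long periods. They are small copies of attractors of the family
\begin{equation}\label{Q}
(\theta,x)\mapsto(\theta+\omega,\;x^2-b(\theta)),\qquad b(\theta)=\beta-\nu(1-\cos2\pi\theta),
\end{equation}
in which the forcing is of order one.

\begin{thm}\label{slow}
For all $\omega>0$ in a set with Lebesgue density one at $0^+$, the map \eqref{Q} has an SNA of period $1$ for a positive measure set of $(\beta,\nu)$ with $0.39<\nu<0.6$.
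\end{thm}

\begin{remark}
We do not prove positive measure for any prescribed frequency, such as the golden mean. We also do not know whether $S_\omega$ has interior points, and we make no claim about the particular parameters simulated in \cite{HH}.
\end{remark}

The mechanism is the following. For small $\omega$, the map \eqref{Q} has a repelling curve $R$, which nevertheless attracts during a part of each turn of the circle. Orbits come exponentially close to $R$, and they leave it only after a long delay. We choose $\nu$ so that they reach the critical point when $b(\theta)$ is maximal, and $\beta$ so that the critical point is then mapped onto $R$ in three steps. This is the collision. For slightly larger $\beta$, one branch of the attractor is occasionally thrown across $R$, and the two branches merge.

We now isolate the properties that will be used. Fix $\tau\ge3$ and a small $w>0$, and put
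\[
W=[w,2w],\qquad \DD=\{\omega\in W:\|k\omega\|\ge w^\tau k^{-\tau}\text{ for all }k\ge1\}.
\]
Then $|W\setminus\DD|=O(w^\tau)$. Consider a $C^\infty$ family of forced maps, defined for $|x|\le3$, with parameters $(\omega,\nu,\mu)\in W\times[\nu_-,\nu_+]\times[0,\mu_1]$. We call it \emph{admissible} if it satisfies (A1)--(A5) below.

\begin{itemize}
\item[(A1)] Each $f_\theta$ is even and has negative Schwarzian derivative. Moreover $1\le f_\theta''\le3$ and $f_\theta(0)\ge-2$.
\item[(A2)] There is a function $a>0$, smooth in $\theta$ and the parameters, with $f_\theta(\pm a(\theta))=-a(\theta+\omega)$. The invariant curve $R=\{x=-a(\theta)\}$ is uniformly repelling.
\item[(A3)] Let $v_k(\theta)=f^k_{\theta-k\omega}(0)$. The minimum of $a-v_2$ equals $-\mu$. It is attained only at $\theta=0$, and it is non-degenerate.
\end{itemize}

We write $R'=\{x=a(\theta)\}$ for the other preimage of $R$, and put $a_j=a(\theta_j)$ and $y_j=x_j+a_j$. Since $v_1<-a$, the band
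\[
B=\{(\theta,x):v_1(\theta)\le x\le\max(v_2(\theta),0)\}
\]
is forward invariant if $\mu_1$ is small. All orbits below lie in $B$, so that $|x_j|\le2$ and $|f'|\le6$. By (A1)--(A3),
\begin{equation}\label{basic}
y_{j+1}=-\kappa_j(a_j-x_j)y_j\ \text{ with }\kappa_j\in[\tfrac12,\tfrac32],\qquad a_j-x_j\ge c\|\theta_j\|^2-\mu .
\end{equation}
In particular, the sign of $y$ alternates as long as the phase is not too close to $0$.

\begin{itemize}
\item[(A4)] There are $C,\gamma,r_1>0$ with the following property. Let $0<r\le r_1$ and $\mu\le2r^3$. Suppose that $\|k\omega\|\ge\frac12w^\tau k^{-\tau}$ for $1\le k\le n$, and that $\|\theta_j\|\ge r$ for $0\le j<n$. Then
\begin{align*}
\log(1/|y_n|)&\le C\log(1/r)+\max\{0,\log(1/|y_0|)-2\gamma n\},\\
\log|D_{0,n}|&\le C\log(1/r)+C\log^+(1/|y_0|)-2\gamma n .
\end{align*}
\item[(A5)] If $\omega\in\DD$, $\mu=0$, and $J$ is even and large, then $f^{J-2}_{-J\omega}(0)=0$ for some $\nu$.
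\end{itemize}

\begin{thm}\label{abstract}
Every admissible family has the following properties.
\begin{enumerate}[a)]
\item For almost every $\omega\in\DD$, there is a positive measure set of $(\nu,\mu)$ for which the map has an SNA of period $1$, attracting almost every point of $B$.
\item For every $\omega\in\DD$, there is a $\nu$ for which the map with $\mu=0$ has an SNA of period $2$.
\end{enumerate}
\end{thm}

In Section 3 we show that \eqref{Q} and its small perturbations are admissible. Section 4 contains the parameter exclusion and the induction. In Section 5 we construct the attractors and transfer them to \eqref{FLM}. Two general lemmas are proved in the appendix.

\section{Preparations: the slowly forced quadratic family}

We first compute some integrals for the unforced maps, and use them to construct $R$. We then follow orbits during one turn of the circle, and deduce (A4) and (A5). In this section $u=2\pi\theta$ and $h=2\pi\omega$.

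\subsection{The unforced maps}
The map $x\mapsto x^2-b$ has the fixed point $-A(b)$, with multiplier $-2A(b)$, where
\[
A(b)=\tfrac12\big(\sqrt{1+4b}-1\big).
\]
Let $d(b)=A(b)+b-b^2$. This is the signed distance from the second image of $0$ to the preimage $A(b)$ of the fixed point. The function $d$ is strictly concave. It vanishes at $0$ and at $b_*=1.54368\ldots$, where $A_*=A(b_*)=0.83928\ldots$ solves $A^3+2A^2=2$.

We recall two classical facts about the interval $[-b,\max(b^2-b,0)]$. For $0<b<\frac34$ it lies in the basin of the fixed point. For $\frac34<b<\frac54$, all its points except the fixed point lie in the basin of a 2-cycle with multiplier $4(1-b)$.

Let $\frac12(b_*-\frac34)\le\nu\le0.6$, and put
\[
\bar b(u)=b_*-\nu(1-\cos u),\qquad m(u)=2A(\bar b(u)).
\]
Define $0<u_1<u_2\le\pi$ by $\bar b(u_1)=\frac54$ and $\bar b(u_2)=\frac34$, so that $m(u_2)=1$. Set
\[
S_+=\int_0^{u_2}\log m\,du,\qquad S_-=-\int_{u_2}^{2\pi-u_2}\log m\,du,
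\]
\[
\chi(b)=\begin{cases}\log|4(1-b)|,&\frac34\le b<\frac54,\\[2pt]
\frac12\log\Big[\dfrac{8b}{A(b)+b}\Big(1-\dfrac{d(b)}{2A(b)}\Big)\Big],&\frac54\le b\le b_*.\end{cases}
\]

\begin{lemma}\label{integrals}
There is $\nu_*\in(0.39,0.6)$ at which $0<S_+=S_-<0.98$, $\partial_\nu(S_+-S_-)<0$, and $\int_0^{u_2}\chi(\bar b(u))\,du<0$.
\end{lemma}

\begin{proof}
Since $\partial_\nu m<0$ on $(0,2\pi)$ and $\log m(u_2)=0$, we have $\partial_\nu S_+<0\le\partial_\nu S_-$. Since $\log 2A(b)$ is concave, we can use Jensen's inequality. At the smallest $\nu$ we have $S_-=0$ and $0<S_+\le\pi\log2A(1.147)<0.98$. At $\nu=0.6$ we have $u_2=1.899\ldots$, and the mean of $\bar b$ is less than $1.25$ on $[0,u_2]$ and less than $0.5$ on $[u_2,2\pi-u_2]$. This gives $S_+<0.71$ and $S_->0.77$, which proves the first two claims.

Put $t=b_*-b$. Concavity and $d(\frac54)>0.412$ give $d(b)\ge1.4t$ on $[\frac54,b_*]$. Since $8b/(A+b)=8(1+A)/(2+A)$, on this interval
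\[
\chi(b)\le\tfrac12\log\frac{8(1+A_*)}{2+A_*}-\frac{1.4t}{4A_*}\le0.823-0.4t .
\]
Now $\nu\,du=dt/\sin u$, and for fixed $t\le b_*-\frac54$ the factor $1/\sin u$ increases with $\nu$. We may therefore evaluate the bound at $\nu=0.6$, where $u_1=1.0350\ldots$:
\[
\nu\int_0^{u_1}\chi\,du\le0.6\big(0.823\,u_1-0.24(u_1-\sin u_1)\big)\Big|_{\nu=0.6}<0.49 .
\]
On the other hand, $\nu\int_{u_1}^{u_2}\chi\,du\le\int_{3/4}^{5/4}\log|4(1-b)|\,db=-\frac12$.
\end{proof}

\subsection{The repelling curve}
Backward iteration near the fixed points can magnify an error by $e^{S_-/h}$. We beat this factor with an approximate solution whose error is about $e^{-1/h}$.

\begin{lemma}\label{curve}
Let $h>0$ be small. There is a periodic solution of
\[
a(u)^2+a(u+h)=b(u),\qquad b(u)=\beta-\nu(1-\cos u),
\]
with $a(u)=A(b(u))+O(h)$. It is real for real arguments. It is holomorphic, and the estimate holds, for $u$ in a strip around $\mathbb R$ and $(\beta,\nu)$ in a complex neighbourhood of $(b_*,\nu_*)$, both independent of $h$.
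\end{lemma}

\begin{proof}
We use the Banach algebra of series $g=\sum g_ke^{iku}$ with the norm $|g|_*=\max_\pm\sum|g_k|e^{\pm k}$. Here $|\nu\cos u|_*=|\nu|\cosh1<0.926$, while $\operatorname{Re}(\beta-\nu)>0.943$. The binomial series shows that $A$ is analytic on the ball $|g-(\beta-\nu)|_*\le0.94$, with $|A'(g)|_*=|(1+4g)^{-1/2}|_*\le1$.

Let $E$ multiply $g_k$ by $e^{ikh}-1$ if $|kh|\le1$, and by $0$ otherwise. Its norm is at most $2\sin\frac12<0.96$, and $|E\,A(b)|_*\le h|\partial_uA(b)|_*=O(h)$. Thus $g\mapsto A(b-Eg)$ is a contraction of the ball of radius $0.01$ around $A(b)$. Its fixed point satisfies $\tilde a=A(b)+O(h)$ and $\tilde a^2+\tilde a+E\tilde a=b$. The error $e(u)=\tilde a(u)^2+\tilde a(u+h)-b(u)$ contains only modes with $|k|>1/h$. Hence it is $O(e^{-0.999/h})$ on a thin strip.

At $\nu_*$ we have $\int_0^{2\pi}\log m=S_+>0$ and $S_-<0.98$. So, if the strip and the neighbourhood are small, any numbers $m_j=2A(b(u+jh))+O(h)$ satisfy
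\begin{equation}\label{back}
|m_0\cdots m_{n-1}|^{-1}\le e^{0.99/h-cn}.
\end{equation}
Put $g_0=\tilde a$ and $g_{n+1}(u)=\sqrt{b(u)-g_n(u+h)}$. Then
\[
(g_{n+1}-\tilde a)(u)=-\frac{(g_n-\tilde a)(u+h)+e(u)}{(g_{n+1}+\tilde a)(u)}.
\]
Suppose that $|g_i-\tilde a|\le h^2$ for $i\le n$. Then $g_{n+1}$ is well defined, and all the denominators are $2A(b)+O(h)$. Iterating the identity and using \eqref{back} gives $|g_{n+1}-\tilde a|=O(e^{-0.009/h})\le h^2$. So this bound holds for all $n$. The differences $g_{n+1}-g_n$ satisfy a recursion of the same form without $e$. By \eqref{back}, $g_n$ converges to a solution.
\end{proof}

For real parameters, $R=\{x=-a\}$ is invariant under \eqref{Q}, and it is uniformly repelling by \eqref{back}. It is the only invariant curve in a fixed neighbourhood of $-A(b)$, since the difference of two such curves would grow exponentially. We use a standard fact \cite{HPS,Stark}: a uniformly repelling invariant curve of a smooth forced map is smooth, persists under perturbation, and depends smoothly on parameters, including $\omega$. A $C^4$-small perturbation moves it only slightly in $C^2$. In particular, (A2) holds.

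By Cauchy's estimates, $a-v_2=d(b(u))+O(h)$ in the $C^2$ norm in $(u,\beta,\nu)$. Since $d'(b_*)<0$, this function has a unique, non-degenerate minimum, at a point $u=O(h)$. Call its value $-\mu$; then $\partial_\beta\mu>0$. We \emph{normalize} the family by using $(\nu,\mu)$ as parameters, and by translating $\theta$ so that the minimum is at $0$. Then (A1)--(A3) hold, and the constant in \eqref{basic} does not depend on $w$. For $\mu=0$ we have $b=\bar b+O(h)$, $2a=m+O(h)$, and
\begin{equation}\label{exact}
y_{j+1}=-(2a_j-y_j)y_j,\qquad f'(x_j)=-2(a_j-y_j).
\end{equation}

\subsection{One turn}
Fix a small $\eta>0$, and put
\[
\nu_\pm=\nu_*\pm\eta^2,\qquad\rho=e^{-\eta/w},\qquad\delta=e^{-\eta^3/w}.
\]
A \emph{turn} is an orbit segment between two consecutive visits of $u$ to $[u_2,u_2+h)$. It is \emph{clean} if all its phases satisfy $\|\theta_j\|\ge\rho$. We write $y_{\rm in}$ and $y_{\rm out}$ for its first and last values of $y$.

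\begin{lemma}\label{turn}
Let $\mu=0$, $\nu\in[\nu_-,\nu_+]$ and $\omega\in W$, where $w$ is sufficiently small.
\begin{enumerate}[a)]
\item In a clean turn, $|y_{\rm out}|\ge\min(3|y_{\rm in}|,2\delta)$.
\item The derivative along a clean turn with $|y_{\rm in}|\ge\delta/2$ has modulus at most $1/3$.
\item For a turn that contains the phase $\theta_0=0$, let $M=\max\{x_j:-1/(20\omega)\le j\le-2\}$. If $\nu=\nu_+$, then $M<-1/2$. If $\nu=\nu_-$ and $|y_{\rm in}|\ge\delta/2$, then $M>1/100$.
\end{enumerate}
\end{lemma}

\begin{proof}
Constants are independent of $\eta$ and $w$, and $o(1)$ refers to $w\to0$. During a turn, $u$ runs from $u_2$ to $u_2+2\pi$, up to $O(h)$.

a) Fix $\eta'\ll\eta^3$. While $|y_j|\le\eta'$, we have $\log|y_{j+1}/y_j|\ge\log m-C\eta'$. If this holds for the whole turn, then $|y|$ grows by a factor $e^{c/h}$. Otherwise, let $j$ be the last time with $|y_j|>\eta'$, and let $u$ be its angle. By \eqref{basic},
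\[
|y_{\rm out}|\ge c\eta'\|\theta_j\|^2\exp\frac1h\Big(\int_u^{u_2+2\pi}\log m-C\eta'\Big).
\]
The integral is non-negative, because $\log m$ is first negative, then positive, and has positive mean. If $\|\theta_j\|\le1/20$, the integral is at least $c$, which compensates for $\|\theta_j\|^2\ge\rho^2$. In all cases $|y_{\rm out}|\ge e^{-C\eta'/h}\ge2\delta$.

For b) and c) we need two observations. Over a bounded number of steps, an orbit is $O(h)$-close to an orbit of an unforced map. So on a compact $u$-interval where $\bar b<\frac34$, every orbit is $o(1)$-close to the fixed point after $o(1/h)$ steps. On a compact interval where $\frac34<\bar b<\frac54$, the same holds with the 2-cycle, for orbits that enter with $|y|\ge c$.

Next, fix $\bar u\in[\pi,2\pi]$ with $S:=\int_{u_2}^{\bar u}\log m<0$. Then $y=o(1)$ on $[\pi,\bar u]$. At the angle $\bar u$, the derivative $D$ since the start of the turn and the value of $y$ satisfy
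\begin{equation}\label{linear}
h\log|D|\le S+o(1),\qquad h\log|y/y_{\rm in}|=S+o(1).
\end{equation}
Indeed, for any small $\eta'>0$ we have $y=o(1)$ at $u_2+\eta'$. From there up to $\bar u$, the integral of $\log m$ stays negative. By \eqref{exact}, $y$ stays $o(1)$ and both multipliers have modulus $m+o(1)$. The initial stretch contributes only $O(\eta')$, which proves \eqref{linear}.

b) Take $\bar u=2\pi-\eta$. Since $S_+-S_-=O(\eta^2)$, we have $-C\eta\le S\le-c\eta$. So at this angle $|D|\le1$ and $|y|\ge e^{-C\eta/h}$.

Now subtract $2\pi$ from $u$. On $[-\eta,u_1+\eta]$ we have $2a>1.4$. Thus $|y_{j+1}|\ge1.3|y_j|$ if $|y_j|\le0.1$, and $|y_{j+1}|\ge c\|\theta_j\|^2$ otherwise. It follows that $|y|\ge e^{-C\eta/h}$ on this interval, and that $|y|\ge c$ at its end.

At every second time $y>0$, so that $|x|<a$. At these times put $V=\sqrt{a^2-x^2}\ge e^{-C\eta/h}$. Label two consecutive such times $0$ and $2$. Let $b_j=b(\theta_j)$, $t=-x_1\in(a_1,b_0]$ and $\tilde d=a_2-v_2(\theta_2)\ge0$. Then
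\[
a_2+x_2=V_0^2(t+a_1),\qquad a_2-x_2=\tilde d+b_0^2-t^2,\qquad \tilde d+b_0^2-a_1^2=2a_2 .
\]
Since $D_{0,2}^2=16t^2(b_0-t)$, we get
\[
\Big(\frac{D_{0,2}V_0}{V_2}\Big)^2=\frac{16t^2}{(t+a_1)(t+b_0)}\cdot\frac{b_0^2-t^2}{\tilde d+b_0^2-t^2}\le\frac{8b_0}{a_1+b_0}\Big(1-\frac{\tilde d}{2a_2}\Big).
\]
On $[-\eta,u_1]$ the right side is $\exp(2\chi(\bar b)+O(h))$, and the weights $V$ telescope. On $[u_1+\eta,u_2-\eta]$ the orbit follows the 2-cycle, so after $o(1/h)$ steps the two-step derivative is $4(1-\bar b)+o(1)$. There are $O(\eta/h)$ other steps. For the whole turn, therefore,
\[
h\log|D|\le\tfrac12\int_0^{u_2}\chi(\bar b(u))\,du+C\eta+o(1)\le-c .
\]

c) On the stretch that defines $M$ we have $a>0.8$. For $\nu=\nu_+$ we can take $\bar u=2\pi$ above, so $y=o(1)$ there and $M<-1/2$. For $\nu=\nu_-$ there is $\bar u$ with $2\pi-\bar u$ comparable to $\eta^2$ and $S=-\eta^3$. At this angle $|y|\ge e^{-C\eta^3/h}$. Suppose that $M\le1/100$. Then, by \eqref{exact}, $|y|$ grows by at least $0.79\cdot1.6>1.2$ in every two of the next $c\eta^2/h$ steps. This is impossible, since $y$ is bounded.
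\end{proof}

\begin{prop}\label{admissible}
Fix $\tau\ge3$ and a sufficiently small $w$. Consider a smooth family with parameters $\omega\in W$ and $(\beta,\nu)$ near $(b_*,\nu_*)$. Suppose that it is even in $x$, and sufficiently $C^4$-close to \eqref{Q} in the variables $(\theta,x,\beta,\nu)$, uniformly in $\omega$. Then it is admissible after normalization.
\end{prop}

\begin{proof}
The normalization and (A1)--(A3) persist. Lemma \ref{turn} concerns a bounded number of steps, and $y_{\rm out}/y_{\rm in}$ extends continuously to $y_{\rm in}=0$. So for the perturbed family and small $\mu$, a clean turn has $|y_{\rm out}|\ge\min(e|y_{\rm in}|,\delta)$, and its derivative is at most $1/e$ if $|y_{\rm in}|\ge\delta$. The signs of $M$ in c) also persist when $|y_{\rm in}|\ge\delta$.

\emph{Verifying (A4).} Let $\varphi(\theta)=\log(1/\|\theta\|)$ if $\|\theta\|<\rho$, and $\varphi=0$ otherwise. Among $n'$ consecutive phases, at most $1+n'(4t)^{1/\tau}/w$ satisfy $\|\theta_j\|<t$. Put $t=\min(\rho,e^{-s})$ and integrate over $0\le s\le\log(1/r)$. As $\rho$ is exponentially small, this gives
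\begin{equation}\label{phi}
\textstyle\sum\varphi(\theta_j)\le\log(1/r)+w^{10}n' .
\end{equation}
Let $Y=\log^+(\delta/|y|)$. By \eqref{basic}, a turn that is not clean increases $Y$ by at most $w^{-2}\sum\varphi-1$, the sum being over the turn. So every turn satisfies
\begin{equation}\label{queue}
Y_{\rm out}\le\max\{0,\;Y_{\rm in}-1+w^{-2}\textstyle\sum\varphi\}.
\end{equation}
After $k$ turns, starting from the value $Y_0$, we therefore have $Y\le w^{-2}\log(1/r)+\max(0,Y_0-k/2)$. Moreover, all but at most $Y_0+1+2w^{-2}\sum\varphi$ of these turns are clean and begin with $Y=0$. Each of the exceptional turns has derivative at most $e^{4/w}$. Hence
\[
\log|D|\le-k+\tfrac5w\big(Y_0+1+2w^{-2}\log(1/r)+4w^7k\big).
\]
The two incomplete turns at the ends contribute $O(\log(1/r))$, with a constant depending on $w$. This proves (A4).

\emph{Verifying (A5).} Take $\theta_0=0$ and $x_{-J}=0$. For the times $-n',\dots,-1$, the bound \eqref{phi} holds without the term $\log(1/r)$, because time $0$ accounts for the first visit in the count. At the start of the first complete turn, $Y=O(\log J)$. For large $J$, \eqref{queue} then gives $Y=0$ at the start of the turn that contains time $0$.

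So $M>0$ at $\nu_-$ and $M<0$ at $\nu_+$, and $M=0$ for some $\nu$. Let $x_j=0$ attain this maximum. Since $y$ alternates in sign, $j$ is even. If $j\le-4$, then $x_{j+2}=v_2(\theta_{j+2})$, which is close to $\bar b^2-\bar b>0$. This contradicts $M=0$. Hence $j=-2$.
\end{proof}

\section{The induction}

We fix an admissible family, and constants may now depend on it. Between two visits to the phases near $0$, an orbit first expands along $R$ and then contracts. The danger is a long contraction followed by a long expansion. We show that this can only happen on very small sets of phases, provided that these sets do not return quickly.

Decrease $\gamma$ so that $\gamma<1$ and $R$ repels at a rate greater than $2\gamma$. Fix an $\omega_0\in\DD$ that is a density point of $\DD$, and a small $\mu_0>0$. Put
\[
\ell=\log(1/\mu_0),\qquad J=2\lceil\ell^2/2\rceil,\qquad I=[-\mu_0^{1/3},\mu_0^{1/3}].
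\]
Let $\nu_0$ be given by (A5) for $\omega_0$ and $J$. Let $\QQ$ be the box of parameters with $|\omega-\omega_0|\le\mu_0$, $|\nu-\nu_0|\le\mu_0$ and $\mu_0\le\mu\le2\mu_0$. For $\omega\in\DD$, return times to $I$ are at least $\mu_0^{-c}$, and (A4) applies outside $I$ with $r=\mu_0^{1/3}$. The scales are
\[
K_0=\ell^{3/2},\qquad K_{s+1}=K_s^8,\qquad n_s=2\lceil K_s^3/2\rceil,\qquad N_s=K_s^{10}.
\]
All statements below hold for sufficiently small $\mu_0$.

\subsection{Transversality}
For $1\le k\le J$, let $G_k(\theta)=a(\theta)-f^k_{\theta-k\omega}(0)$.

\begin{lemma}\label{trans}
For all parameters in $\QQ$, we have $G_J(\theta)\le-\mu_0/2$ when $|\theta|\le\mu_0$. For each $(\omega,\nu)$, and all $\mu$ outside a set of measure $\mu_0/\ell$, the following holds for $\theta\in I$ and $k\le J$:
\begin{equation}\label{tr}
|G_k(\theta)|\le\mu_0^2\quad\Longrightarrow\quad|\partial_\theta G_k|\ge\ell^{-3}\sqrt{\mu_0},\quad|\partial_\omega G_k|\le\ell^C\sqrt{\mu_0}.
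\end{equation}
\end{lemma}

\begin{proof}
Since $G_1\ge c$, we may take $k\ge2$. Write $G_k=g(\theta,X)$, where $X=f^{k-2}_{\theta-k\omega}(0)$ and $g(\theta,x)=a(\theta)-f^2_{\theta-2\omega}(x)$. By (A1) and (A3), $g+\mu\ge c(\theta^2+x^2)$ for $x$ in the band. For all parameters, $g+\mu$ vanishes to second order at $(0,0)$.

On $I\times\QQ$ we have $\|\theta-j\omega\|\ge\ell^{-C}$ for $1\le j\le J$. By (A4) with $r=\ell^{-C}$, all the products $D_{i,j}$ along the orbit defining $X$ are at most $\ell^C$. By the chain rule, the first and second derivatives of $X$, in $\theta$ and the parameters, are also at most $\ell^C$. For $k=J$, $X$ vanishes at $(\theta,\omega,\nu,\mu)=(0,\omega_0,\nu_0,0)$, and the same bounds hold for $0\le\mu\le\mu_0$. This gives the first claim.

Fix $(\omega,\nu)$ and $k$. At a point where $|G_k|\le\mu_0^2$ we have $|\theta|+|X|\le C\sqrt{\mu_0}$, which gives the bound on $\partial_\omega G_k$. If such a point exists, then $|X|\le\mu_0^{1/4}$ for all $\theta\in I$ and $\mu\in[\mu_0,2\mu_0]$. Hence $\partial_\theta^2G_k\ge c$ and $\partial_\mu G_k\le-\frac12$ there.

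Exclude those $\mu$ for which $|\min_IG_k|\le\mu_0\ell^{-4}$ for some such $k$. Their measure is at most $4J\mu_0\ell^{-4}<\mu_0/\ell$. For the other $\mu$, at a point where $|G_k|\le\mu_0^2$, convexity gives $(\partial_\theta G_k)^2\ge c(G_k-\min_IG_k)\ge c\mu_0\ell^{-4}$.
\end{proof}

\subsection{Critical sets}
An orbit segment is \emph{$K$-rising at rate $\gamma$} if $|D_{i,j}|\ge e^{\gamma(j-i)-K}$ for all $i\le j$ in it. It is \emph{$K$-falling at rate $\gamma$} if $|D_{i,j}|\le e^{K-\gamma(j-i)}$ for all $i\le j$ in it. Let $\Gamma_j$ be the gradient of $f_{\theta_0+j\omega}(x)$ with respect to $(\theta_0,\omega)$, at the fixed value $x=x_j$. Thus $|\Gamma_j|\le C(1+|j|)$.

\begin{dfn}\label{crit}
Let $K=K_s$ and $n=n_s$. The \emph{critical set} $\CC_s$ consists of those $\theta_0\in I$ for which there is an orbit on a time interval $[-k,n]$, with $1\le k\le n$, such that:
\begin{enumerate}[a)]
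\item it is $K$-falling on $[-k,0]$ and $K$-rising on $[0,n]$, at rate $\gamma$;
\item either $k=n$ or $|x_{-k}|\le e^{-n}$;
\item $x_j>0$ for at most $n/\ell$ times $j\in[0,n)$;
\item the vector $T=(T_\theta,T_\omega)=\sum_{j=-k}^{n-1}D_{j+1,0}\,\Gamma_j$ satisfies $|T_\theta|\ge\mu_0$ and $|T_\omega|\le e^{\sqrt\ell}|T_\theta|$.
\end{enumerate}
\end{dfn}

These conditions define a closed subset of $I\times\QQ$.

\begin{lemma}\label{exclusion}
We have $|\CC_s|\le e^{-\gamma n_s/5}$. For each $(\nu,\mu)$, the set of $\omega\in\DD$ in the box which violate
\begin{equation}\label{nonres}
\CC_s\cap(\CC_s+q\omega)=\emptyset\qquad\text{for all }s\ge0\text{ and }1\le q\le N_{s+1}
\end{equation}
has measure at most $\mu_0^2$.
\end{lemma}

\begin{proof}
Fix $(\nu,\mu)$ and $s$, and let $\xi=e^{-K^2}$. The \emph{type} of an orbit as in Definition \ref{crit} consists of $k$, the cell of a $\xi$-grid containing $(\theta_0,\omega,x_{-k})$, and the signs of $x_0,\dots,x_{n-1}$. By c), there are at most $e^{\gamma n/20}$ types. We claim that two orbits of the same type satisfy
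\begin{equation}\label{lip}
|\Delta\theta_0|\le3e^{\sqrt\ell}|\Delta\omega|+e^{-\gamma n/4},
\end{equation}
where $\Delta$ denotes the difference between them.

Let $\tilde D_j$ be the mean slope of the first orbit's map $f_{\theta_j}$ between the two points at time $j$. Then
\begin{equation}\label{diff}
\Delta x_{j+1}=\tilde D_j\Delta x_j+\tilde\Gamma_j\cdot(\Delta\theta_0,\Delta\omega),\qquad|\tilde\Gamma_j-\Gamma_j|\le Cn^2(\xi+|\Delta x_j|).
\end{equation}
We first show that $|\Delta x_j|\le\xi^{1/2}$ for $-k\le j\le n/2$. For $j\le0$ we use induction on $j$. As long as the bound holds, Lemma \ref{products} bounds the products of the $\tilde D_i$ by $2e^K$, and then \eqref{diff} gives $|\Delta x_j|\le Cn^2e^K\xi$.

For $j\ge0$, the two points lie on the same side of $0$. On a monotone branch with negative Schwarzian derivative, the mean slope is at least the geometric mean of the slopes at the endpoints, in modulus \cite[Ch.~IV.1]{dMvS}. The slopes are at least $e^{-K}$, and the two maps differ by $O(n\xi)$ in $C^1$. Hence $|\tilde D_i\cdots\tilde D_{j-1}|\ge\frac12e^{\gamma(j-i)-K}$. Solving \eqref{diff} backwards from time $n$ gives $|\Delta x_j|\le Ce^K(e^{-\gamma(n-j)}+n^2\xi)$, as required.

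Now solve \eqref{diff} forwards from $-k$ and backwards from $n/2$, and equate the two expressions for $\Delta x_0$. The boundary terms are small by a) and b). The result is
\[
|\tilde T\cdot(\Delta\theta_0,\Delta\omega)|\le e^{-\gamma n/3},
\]
where $|\tilde T-T|\le\xi^{1/3}$ by Lemma \ref{products}. Together with d), this proves \eqref{lip}.

Taking $\Delta\omega=0$ gives the bound on $|\CC_s|$. A violation of \eqref{nonres} with $\omega\in\DD$ requires $q\ge\mu_0^{-c}\gg e^{\sqrt\ell}$. Fix $q$ and the types at $\theta_0$ and at $\theta_0+q\omega$. Since $q\xi\ll1$, two applications of \eqref{lip} show that any two such violations satisfy $q|\Delta\omega|\le6e^{\sqrt\ell}|\Delta\omega|+2e^{-\gamma n/4}$. So these frequencies lie in an interval of length $e^{-\gamma n/4}$. The total measure is at most $\sum_sN_{s+1}e^{\gamma n_s/10-\gamma n_s/4}\le\mu_0^2$.
\end{proof}

A parameter in $\QQ$ is \emph{good} if $\omega\in\DD$ and both \eqref{tr} and \eqref{nonres} hold. The good parameters form a Borel set. By Fubini's theorem, their proportion in $\QQ$ tends to $1$ as $\mu_0\to0$. We now fix a good parameter.

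\subsection{Base case}
Choose a small $d_0>0$. Along an orbit that stays within $d_0$ of $R\cup R'$, both the derivative and the distance to $R\cup R'$ grow at least like $ce^{2\gamma n}$. On such an orbit $x<0$, except possibly at the first point.

If $x_i$ is at distance at least $d_0$ from $R\cup R'$, then $|y_{i+1}|\ge d_0^2/2$. By (A4), from time $i$ up to and including the next visit to $I$, the orbit is $K_0$-falling at rate $2\gamma$ and satisfies
\[
|y|\ge\mu_0^{C_1},
\]
for a fixed constant $C_1$. We call points with this last property \emph{far}.

We record one more consequence of (A4). Suppose that $\theta_0\in I$, and that $x_{-J}$ is far with $y_{-J}>0$. Applying (A4) to all the points between $x_{-J}$ and $0$ gives
\begin{equation}\label{shadow}
|x_j-f^{J+j}_{\theta_{-J}}(0)|\le e^{-c\ell^2}\qquad(-J/2\le j\le0).
\end{equation}

A \emph{decomposition} of a finite orbit segment divides it at certain interior times, the \emph{cuts}, into \emph{pieces}. Each piece is divided at a \emph{peak} into a \emph{rising run} followed by a \emph{falling run}. Runs may be empty.

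At level $0$, the cuts are the visits to $I$. The peak of a piece is its first time at distance at least $d_0$ from $R\cup R'$, or its right endpoint if there is no such time. All points of a non-empty falling run of level $0$ are far.

\subsection{Inductive step}
Call a run of level $s$ \emph{big} if its total derivative $D$ satisfies $\big|\log|D|\big|\ge K_s^7$, and \emph{small} otherwise. The decomposition of level $s+1$ is defined by two rules.
\begin{itemize}
\item Keep exactly those cuts whose two adjacent runs are both big.
\item If a new piece is a single old piece, keep its peak. Otherwise, put the peak at the end of its last big rising run, or at its left endpoint if it has none.
\end{itemize}
Let $\epsilon_s=\sum_{i<s}K_i^{-2}$. Then $\epsilon_s\le2\ell^{-3}<\gamma/2$.

\begin{prop}\label{induction}
For every finite orbit segment in $B$ and every $s\ge0$, the decomposition of level $s$ has the following properties.
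\begin{enumerate}[(i)$_s$]
\item Consecutive cuts are more than $N_s$ apart. If $s\ge1$, their phases lie in $\CC_{s-1}$.
\item The runs are $K_s$-rising and $K_s$-falling, respectively, at rate $2\gamma-\epsilon_s$.
\item Among any $t$ consecutive steps, at most $K_s+\epsilon_st$ belong to runs of different kinds at levels $0$ and $s$.
\item Let $v$ be a cut. Then $|D_{v,v+t}|\ge e^{\gamma t-K_0}$ and $|D_{v-t,v}|\le e^{K_0-\gamma t}$, as long as $v\pm t$ lies in the adjacent run. Each adjacent run contains the corresponding run of level $0$. Either the two coincide, or the latter has length at least $N_0/2$.
\end{enumerate}
\end{prop}

\begin{proof}
The case $s=0$ was established above. Assume (i)$_s$--(iv)$_s$, and write $K=K_s$, $N=N_s$, $n=n_s$ and $H=K^7$.

By (ii)$_s$, a small run has length at most $CH$, and $\big|\log|D_{i,j}|\big|\le H+2K$ inside it. So if a piece lies between two cuts and one of its runs is small, then the other has length at least $N/2$ and is big.

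Suppose that a big falling run ends at a discarded cut. The next rising run is then small. So the next falling run is big, unless it ends the whole segment. Repeating this, we see that \emph{within a new piece, no big rising run comes after a big falling run}. Hence only small runs change their kind.

\emph{Verifying (ii)$_{s+1}$ and (iii)$_{s+1}$.} A window of $t$ steps meets at most $2+t/N$ old pieces. Each of them contains at most $CH$ steps that change kind, and costs at most $CH$ in the estimate of $\log|D|$. Both statements follow from $K+CH(2+t/N)\le K^8+tK^{-2}$.

\emph{Verifying (iv)$_{s+1}$.} Let $v$ be a new cut. Its old rising run is big, so it is part of the new one. If the new one is longer, then the old piece after $v$ lies between two cuts and has a small falling run. In that case the old rising run has length at least $N/2$. For $t\le N/2$ we use (iv)$_s$. For $t\ge N/2$ we use (ii)$_{s+1}$ and $K_{s+1}\le\gamma t/2$. Likewise, the falling run before $v$ is extended only if the old piece before $v$ lies between two cuts and has a small rising run, and the same argument applies.

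\emph{Verifying (i)$_{s+1}$.} By \eqref{nonres}, it suffices to show that the phase of a new cut lies in $\CC_s$. Let the cut be at time $0$. We check Definition \ref{crit}, using the two adjacent runs of level $s$.

The rising run is big, so its length is at least $H/2\ge n$. If the falling run has length at least $n$, take $k=n$. Otherwise it contains a time $-k$ with $|f'(x_{-k})|\le e^{-H/n}$, and then $|x_{-k}|\le e^{-n}$. This gives a) and b). A step with $x_j>0$ is either falling at level $0$, or the first step of a piece of level $0$. So c) follows from (iii)$_s$ and (i)$_0$.

It remains to prove d). Write $\approx$ for equality up to $e^{-c\ell^2}$, and $\nabla$ for the gradient in $(\theta_0,\omega)$. By (iv)$_s$, the terms of $T$ with $|j|\ge J/2$ have sum $\approx0$.

The rising run of level $0$ has length at least $\ell^{10}$, and $x_0$ is far. So, for $0\le j\le J$, the point $x_j$ is within $e^{-\ell^9}$ of the orbit of $(\theta_0,a(\theta_0))\in R'$. Differentiate the identity $f^J_{\theta_0}(a(\theta_0))=-a(\theta_0+J\omega)$ and divide by $D_{0,J}$. This gives
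\[
\sum_{j\ge0}D_{j+1,0}\Gamma_j\approx-\nabla a(\theta_0).
\]
For negative times, let $k'=\min(k,J)$, and compare our orbit with the orbit that starts at $x=0$ at time $-k'$. If $k<J$, they are within $6^Je^{-n}$ of each other. If $k\ge J$, then $-J$ lies in the falling run of level $0$, by (iv)$_s$. So $x_{-J}$ is far. Also $y_{-J}>0$, because $y_0>0$ and $J$ is even. Thus \eqref{shadow} applies. In both cases, Lemma \ref{products} with $K_0$ gives
\[
x_0\approx f^{k'}_{\theta_0-k'\omega}(0),\qquad\sum_{j<0}D_{j+1,0}\Gamma_j\approx\nabla f^{k'}_{\theta_0-k'\omega}(0).
\]
Hence $G_{k'}(\theta_0)\approx0$ and $T\approx-\nabla G_{k'}(\theta_0)$. Now d) follows from \eqref{tr}.
\end{proof}

\section{Proof of the main theorem}

We construct the attractor first beyond the collision, and then at the collision. Finally, we find admissible families inside the logistic map.

\subsection{The attractor beyond the collision}
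Here we prove Theorem \ref{abstract}a). We show that far points contract for all time, that the two sides of $R$ merge, and that almost every orbit is eventually caught. Fix a good parameter, and let
\[
\GG=\{\theta:\theta+j\omega\notin I\text{ for }|j|\le N_0,\ \text{ and }\theta+j\omega\notin\CC_s\text{ for }|j|\le N_{s+1},\ s\ge0\}.
\]
By Lemma \ref{exclusion}, $|\GG|\ge1-\mu_0^{1/4}$.

\begin{lemma}\label{far}
If $\theta_0\in\GG$ and $x_0$ is far, then $|D_{0,n}|\le e^{2K_0-\gamma n}$ for all $n\ge0$. If in addition $n\ge N_0$ and $\theta_n\in\GG$, then $x_n$ is far.
\end{lemma}

\begin{proof}
Decompose the segment $[0,n]$. At level $0$, the first peak occurs before time $C\ell$. This remains true at every level. Indeed, if the first piece of level $s$ is not the whole segment, then it is longer than $N_s$, since $\theta_0\in\GG$. So its rising run is small and its falling run is big. No big rising run follows within the new piece, and the peak stays where it is or moves to $0$.

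Let $s$ be the first level without cuts. If $s\ge1$, then $n>N_{s-1}\gg K_s$. So the bound on $D_{0,n}$ follows from (ii)$_s$.

Suppose that $\theta_n\in\GG$ and that $x_n$ is not far. Then the last peak of level $0$ is at time $n$. At each level that has a cut, the last piece is long, so its rising run is big, and the last peak stays at $n$. At level $s$ there is only one peak. Hence $n\le C\ell<N_0$.
\end{proof}

\emph{Merging.} Let $L$ be even, with $N_0<L\le N_0+2$. Consider the phases $|\theta_0|\le\mu_0$ for which $\theta_{\pm L}\in\GG$. The conditions involving $I$ hold automatically, because returns to $I$ are slow. The other conditions remove a set of measure at most $\sum_s6N_{s+1}|\CC_s|\ll\mu_0$. So the set $\mathcal E$ of the corresponding phases $\theta_{-L}$ has positive measure.

Let $\theta_{-L}\in\mathcal E$, and let $x_{-L}$ be far. If $y_{-L}<0$, then $x_0<-a_0$. If $y_{-L}>0$, then \eqref{shadow} and Lemma \ref{trans} give $x_0>a_0$. In both cases $y_1>0$, and hence $y_L<0$. By Lemma \ref{far}, $x_L$ is far. The far points with $y<0$ form an interval, which is contracted by Lemma \ref{far}. So, if $F_\theta$ denotes the compact set of far points over $\theta$,
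\begin{equation}\label{sync}
\diam f^n_\theta(F_\theta)\le C(\mu_0)e^{-\gamma n}\qquad(\theta\in\mathcal E,\ n\ge0).
\end{equation}

\emph{The graph.} For a.e.\ $\theta$ there are infinitely many $n>0$ with $\theta-n\omega\in\mathcal E$, and they are more than $N_0$ apart. The corresponding sets $f^n_{\theta-n\omega}(F_{\theta-n\omega})$ are nested by Lemma \ref{far}. By \eqref{sync}, they shrink to a point $\psi(\theta)$. The function $\psi$ is measurable and invariant, and $\psi(\theta)$ is far for a.e.\ $\theta\in\GG$. By Lemma \ref{far} and the ergodic theorem, its Lyapunov exponent is at most $-\gamma$.

\emph{The basin.} For a.e.\ $\theta_0$, the forward orbit visits $\GG$ with frequency $|\GG|$, and visits $\mathcal E$ infinitely often. By the Borel--Cantelli lemma we may also assume that, for large $s$, it avoids $\CC_{s-1}$ up to time $N_s$.

If $x_j$ is far at some time with $\theta_j\in\GG$, then the orbit is also far at a later visit to $\mathcal E$. By \eqref{sync}, it converges exponentially to $\psi$. Let $Z$ be the set of the remaining points $x_0$ in the fibre of $B$.

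Take $x_0\in Z$ and $n=2\lfloor N_s/2\rfloor$, with $s$ large. At most $n/\ell$ times in $[0,n]$ are far. At level $s$ this segment is a single piece, and by (iii)$_s$ its falling run is shorter than $n/2$. Hence $|D_{0,n/2}|\ge e^{\gamma n/2}$. Points with $x\ge0$ are far, so there are at most $e^{\gamma n/4}$ possible sets $\{j<n/2:x_j\ge0\}$. The map $f^{n/2}_{\theta_0}$ is injective on the points that share such a set. Thus $|Z|\le4e^{-\gamma n/4}$, and letting $s\to\infty$ gives $|Z|=0$.

\emph{Strangeness.} By minimality of the rotation, a continuous invariant curve in $B$ either equals $R$ or is disjoint from it. The second case is impossible, since $y$ changes sign at every step with phase outside $I$. As $\psi$ is far on $\GG$, it is not a.e.\ equal to a continuous function. By Lemma \ref{discont}, it is an SNA.

\emph{Almost every frequency.} Among the Borel sets of frequencies in $\DD$ that satisfy the conclusion of a), let $\Omega$ have maximal measure. Suppose that $\DD\setminus\Omega$ has positive measure, and take $\omega_0$ in it to be a density point. By Fubini's theorem, a proportion tending to $1$ of the frequencies in $\QQ$ have a positive measure set of good $(\nu,\mu)$. So $\Omega$ can be enlarged, which is a contradiction. \qed

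\subsection{The attractor at the collision}
Here we prove Theorem \ref{abstract}b). Let $\omega\in\DD$ and $\mu=0$. For even $J$, put $\psi_J(\theta)=f^J_{\theta-J\omega}(0)$. Suppose that
\[
\|\theta-j\omega\|\ge c(\theta)j^{-\tau}\qquad\text{for all }j\ge1.
\]
This holds for $\theta=0$, and for a.e.\ $\theta$. By (A4), $|\psi_{J+2}(\theta)-\psi_J(\theta)|\le J^Ce^{-2\gamma J}$ for large $J$. So $\psi_J(\theta)$ converges to a limit $\psi(\theta)$, uniformly in $\nu$, and $\psi$ is invariant under $\Phi^2$.

Apply the first inequality of (A4) successively on the dyadic time intervals $[-2n,-n]$. This gives $|y_{-n}|\ge n^{-C}$ along these orbits, for all dyadic $n$ with $n(\theta)\le n\le J$. Hence $\psi(\theta)>-a(\theta)$.

Almost every $\theta$ satisfies the same arithmetic condition in forward time. By (A4), $\psi$ then has a negative Lyapunov exponent, and attracts every point of $B$ above $R$ in almost every fibre.

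By (A5), there are parameters $\nu_J$ at which $\psi_J(0)=v_2(0)=a(0)$. Let $\nu$ be an accumulation point of these. Then $\psi(0)=a(0)$. Suppose that $\psi$ agrees a.e.\ with a continuous function $\tilde\psi$. Its graph is invariant and is not $R$, so it keeps a positive distance from $R$. Then (A4) gives $\tilde\psi(0)=\lim\psi_J(0)=a(0)$. But this implies $\tilde\psi(2\omega)=-a(2\omega)$, a contradiction. By Lemma \ref{discont}, applied to $\Phi^2$, $\psi$ is an SNA. \qed

\medskip
Theorem \ref{slow} follows from Theorem \ref{abstract}a) and Proposition \ref{admissible}, with $\tau=3$ and $w\to0$.

\subsection{Periodic windows of the logistic map}
The rescaling below is classical for unforced maps; see \cite{EE}. Let $l_c(z)=cz(1-z)$, and put
\[
P(\zeta;c_1,\dots,c_{p-1})=l_{c_{p-1}}\circ\dots\circ l_{c_1}(4^{1-p}\zeta).
\]
As $p\to\infty$, $P$ converges to $\sin^2\sqrt\zeta$, uniformly for bounded complex $\zeta$ and complex $c_j$ with $|c_j-4|\le p^{-2}$. Indeed, $l_4(\sin^2t)=\sin^22t$, and for fixed $k$, all but the last $k$ maps together act as multiplication by a power of $4$, with relative error $O(4^{-k}+1/p)$. By Cauchy's estimates, $\partial_{c_j}P=O(p^2)$ on a smaller domain.

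The limit function equals $\frac12$ at $\pi^2/16$, with derivative $2/\pi$. So there are real numbers $\zeta_p\to\pi^2/16$ such that $P(\zeta_p;\alpha_p,\dots,\alpha_p)=\frac12$, where $\alpha_p=4-4^{2-p}\zeta_p$. Let $\lambda=4^{p-1}\partial_\zeta P$ at this point; it is comparable to $4^p$. In \eqref{FLM}, substitute
\[
\alpha(1+\varepsilon\cos2\pi\theta)=\alpha_p+\lambda^{-2}b(\theta),\qquad z=\frac12+\frac x{4\lambda},
\]
with $b$ as in \eqref{Q}. The map $(\beta,\nu)\mapsto(\alpha,\varepsilon)$ is a diffeomorphism near $(b_*,\nu_*)$. For large $p$ its image lies in $U$, with $0<\varepsilon<1$ and $\alpha(1+\varepsilon)<4$. We have
\[
1-z_1=4^{1-p}\zeta_p+\frac{x_0^2-b(\theta_0)+O(4^{-p})}{4\lambda^2}.
\]
Since $l_c(z_1)=l_c(1-z_1)$, Taylor's formula for $P$ gives
\[
x_p=x_0^2-b(\theta_0)+O(p^34^{-p}).
\]
This holds uniformly for real $\omega$, and for $(\theta_0,x_0,\beta,\nu)$ in a complex neighbourhood of the real domain. So it also holds in $C^4$. The function $x_p$ is even in $x_0$.

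Fix $\tau$ and a small $w$. For large $p$ and any integer $i$, write $\omega=(i+\omega')/p$ with $\omega'\in W$. By Proposition \ref{admissible}, the $p$-th iterate of \eqref{FLM} is an admissible family with frequency $\omega'$.

\begin{proof}[Proof of the Main Theorem]
i) Take $\tau=3$. The doubling map is ergodic, so for a.e.\ $\omega$ there are arbitrarily large $p$ with $p\omega\bmod1\in\DD$. For each pair $(p,i)$, Theorem \ref{abstract}a) excludes only a null set of frequencies. There are countably many pairs, and the statement follows.

ii) Let $\|k\omega\|\ge\kappa k^{-\sigma}$, and take $\tau=3\sigma$. For fixed $k$, any two integers $p$ with $\|kp\omega\|<w^\tau k^{-\tau}$ differ by at least $(\kappa/2)^{1/\sigma}k^2w^{-3}$, and $p=0$ is one of them. Summing over $k$, only $O(w^3N)$ integers $p\in[1,N]$ satisfy any of these inequalities. On the other hand, $(w+o(1))N$ of them have $p\omega\bmod1\in W$. So, for small $w$, there are arbitrarily large $p$ with $p\omega\bmod1\in\DD$. Now apply Theorem \ref{abstract}b).
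\end{proof}

\appendix
\section{Two technical lemmas}

\begin{lemma}\label{products}
Let $K$ be large, $0<\gamma\le1$, $n\le e^K$ and $\xi\le e^{-10K}$. Suppose that the numbers $t_0,\dots,t_{n-1}$ satisfy $|t_i\cdots t_{j-1}|\le e^{K-\gamma(j-i)}$ for all $i\le j$, and that $|\tilde t_i-t_i|\le\xi$. Then
\[
|\tilde t_i\cdots\tilde t_{j-1}-t_i\cdots t_{j-1}|\le\xi e^{4K-\gamma(j-i)}.
\]
\end{lemma}

\begin{proof}
Expand the product. A term with $k$ factors $\tilde t-t$ is at most $(\xi e^{K+1})^ke^{K-\gamma(j-i)}$, and there are at most $n^k$ such terms. Sum over $k\ge1$.
\end{proof}

On a $K$-rising segment we apply this lemma to the reciprocals of the derivatives. A small error in a derivative is then multiplied by at most $2e^{2K}$.

The next lemma is essentially due to Sturman and Stark \cite{SS}.

\begin{lemma}\label{discont}
Let $\psi$ be a bounded invariant graph of a $C^1$ forced map over an irrational rotation, with negative Lyapunov exponent. If $\psi$ is not a.e.\ equal to a continuous function, then it satisfies Definition \ref{SNA}iii).
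\end{lemma}

\begin{proof}
Lift Lebesgue measure to the graph, and let $\mathcal K$ be the support of the lift. Then $\Phi(\mathcal K)=\mathcal K$. If a version of $\psi$ is continuous at $\theta$, then the fibre $\mathcal K_\theta$ is a single point. Suppose that this happens on a set of positive measure. By ergodicity, almost every fibre is a single point, so $\mathcal K$ is uniquely ergodic.

Choose $t>0$ such that the continuous function $\log(|f'|+t)$ has negative mean. Its Birkhoff averages converge uniformly on $\mathcal K$. So there are $N$ and $d>0$ such that $|(f_\theta^N)'|\le\frac12$ within distance $d$ of $\mathcal K$.

The set $\{\theta:\diam\mathcal K_\theta<d\}$ is open and non-empty, and on it $\diam\mathcal K_{\theta+N\omega}\le\frac12\diam\mathcal K_\theta$. It is therefore forward invariant under rotation by $N\omega$, and so equals $\T$. The same inequality now shows that every fibre is a point. Hence $\mathcal K$ is the graph of a continuous function, which is a contradiction.
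\end{proof}

\end{document}
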